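# Derivation of the spinorial Boltzmann equation from the unitary dynamics of a particle among quantum spins

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a particle with spin, moving in three dimensions through a random gas of impurities that carry quantum spins, obeys a matrix-valued linear Boltzmann equation on the kinetic scale. No Markov or Born approximation is assumed. The collision operator contains the full multichannel T-matrix and allows for inelastic spin flips and for a spatially varying polarization of the impurities. The error is a power of the scaling parameter, uniformly in the initial state and over the whole range from low density to weak coupling. For isotropic exchange we obtain Bloch equations that relax towards the local polarization of the environment, and we derive the spin-transfer torque on the impurities.

## I. Introduction

Spin transport in magnetic materials is usually computed from drift-diffusion models [1], or from the kinetic equation behind them [2],

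$$\partial_TF+2p\cdot\nabla_XF=Q(F).\tag{1}$$

Here $F(T,X,p)$ is a positive matrix, and $Q$ describes precession and collisions. The question is which $Q$ follows from quantum mechanics.

Stickler and Possanner [3] studied this question for a particle that interacts with many spins through a pair potential. They start from a Lindblad equation and take a formal semiclassical limit. Their operator is of second order in the potential, even at low density, and has no energy constraint. It also cannot polarize an unpolarized particle density, whatever the state of the environment. Matrix collision operators built from the T-matrix go back to Waldmann and Snider [4] (see also [5]), but these derivations are formal too.

Rigorous results mostly concern a spinless particle in a classical random potential. The weak-coupling limit is due to Spohn [6] and to Erdős and Yau [7]. The low-density limit was obtained by Eng and Erdős [8] and extended by Mikkelsen [9], both for small smooth potentials and without a stated rate. For scalar weak disorder, much longer times have been reached [10]. Quantum environments have been treated for a spinless particle coupled to phonons [11], for an immobile system in a dilute gas [12], and for a lattice particle whose hopping vanishes with the coupling [13]. To our knowledge, no earlier work derives (1) with spin coherence from the unitary dynamics of a particle among quantum spins.

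We give such a derivation. The impurity spins do not relax, and they become entangled with the particle. The main theorem (Sec. VI) covers the low-density and weak-coupling scalings considered in [3] and all scalings between them. The error is $C\varepsilon^ce^{CT}$, where $\varepsilon$ is the ratio of microscopic to macroscopic lengths.

The proof has no diagrammatic expansion. We represent the environment in a Fock space, as Breteaux [14] did for a Gaussian field, and remove triple clusters of impurities by an estimate in the spirit of Kato smoothness [15]. A Ward identity then gives the kinetic equation. The use of resolvent bounds and closed equations in place of diagrams follows Black, Drogin and Hernández [10]. The dispersive argument in App. B adapts one of Journé, Soffer and Sogge [16].

Section II specifies the model and Sec. III its Fock representation. Section IV derives an effective equation for the resolvent. Section V discusses the collision operator, and Sec. VI contains the theorem and the application to spin transfer. Technical estimates are proved in Apps. A–E.

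## II. Notations and modeling

We set $\hbar=1$ and the mass to $1/2$. The particle has position $x\in\mathbb R^3$, momentum $p=-i\nabla$ and spin space $\mathbb C^n$. Macroscopic variables are $X=\varepsilon x$ and $T=\varepsilon t$. Each impurity has the internal space $\mathbb C^{n_B}$ and Hamiltonian $h=\sum_a\omega_a\Pi_a$, with spectral projections $\Pi_a$. The trace over impurity states is $\mathrm{tr}_B$.

For a matrix function $a(X,p)=\int e^{i(\xi\cdot X+u\cdot p)}d\mu(\xi,u)$ we put

$$\|a\|_j=\int(1+|\xi|+|u|)^j\,d|\mu|,\qquad \mathrm{Op}^w(a)=\int e^{i(\varepsilon\xi\cdot x+u\cdot p)}d\mu .$$

If $a=\int e^{i\xi\cdot X}\hat a(\xi,p)\,d\xi$, we also use $\mathrm{Op}(a)=\int e^{i\varepsilon\xi\cdot x}\hat a(\xi,p)\,d\xi$. Its norm is at most $\int\sup_p|\hat a|\,d\xi$.

The environment is described by a spinorial density $N(X)\ge0$, an $n_B\times n_B$ matrix. The set $Y$ of impurity positions is a Poisson process with intensity $\varepsilon\lambda^{-2}\,\mathrm{tr}N(\varepsilon y)$. The impurity at $y$ starts in the state $N(\varepsilon y)/\mathrm{tr}N(\varepsilon y)$, and the particle starts in an arbitrary state $\rho_0$. The Hamiltonian is

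$$H^Y=p^2+\varepsilon\,\mathrm{Op}^w(\Omega_0)+\sum_{y\in Y}(h_y+\lambda U_y),\qquad \sqrt\varepsilon\le\lambda\le1 .\tag{2}$$

Here $U_y=U(x-y)$ acts on the particle's spin and on impurity $y$. The hermitian symbol $\Omega_0(X,p)$ describes exchange and spin-orbit fields. Low density corresponds to $\lambda=1$ and weak coupling to $\lambda=\sqrt\varepsilon$.

Let $\theta_y$ be the indicator of $|x-y|\le1$. We make three assumptions.

**(A1)** $U$ is hermitian, supported in the unit ball $B$, and bounded by $C_0$. The density $N$ is integrable, commutes with $h$, and satisfies $\|N\|_2\le C_0$.

**(A2)** The field $\Omega=\Omega_0+\lambda^{-1}\mathrm{tr}_B[N\int U\,dr]$, which includes the mean field, satisfies $\|\Omega\|_2\le C_0$.

**(A3)** For $|Y|\le2$, the operator (2) with $\Omega_0=0$ satisfies $\|\theta_y(H^Y-z)^{-1}\theta_{y'}\|\le C_0$ for all $y,y'\in Y$ and $\mathrm{Im}\,z>0$.

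Assumption (A2) plays the role of the weak scaling of the spin Hamiltonian in [3]. At $\lambda=1$ it only asks that $\|\Omega_0\|_2$ be bounded. At weak coupling the mean field must be small or compensated.

Assumption (A3) concerns one or two impurities only. It holds if $\lambda\sup|U|$ stays below a constant smaller than $1$. It also holds for $h=0$ and any $U\ge0$, of any strength (App. A).

The notation $\lesssim$ hides constants that depend only on $C_0,n,n_B,h$. In particular, they do not depend on the size of the sample.

Let $\rho(t)$ be the reduced state of the particle, averaged over $Y$. Its Husimi matrix is

$$F^\varepsilon(T,X,p)=(2\pi\varepsilon)^{-3}\langle\varphi_{X,p},\rho(T/\varepsilon)\varphi_{X,p}\rangle,\qquad \varphi_{X,p}(x)=(\varepsilon/\pi)^{3/4}e^{ip\cdot x-|\varepsilon x-X|^2/2\varepsilon}.$$

It is positive, and $\int\mathrm{tr}F^\varepsilon=1$. By linearity it suffices to treat $\rho_0=|\psi\rangle\langle\psi|$ with $\|\psi\|=1$.

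## III. Fock representation of the environment

Let $\mathfrak m$ be the space of $n_B\times n_B$ matrices with the Hilbert–Schmidt product. Impurity operators act on it by left multiplication. Let $\mathcal H$ consist of the functions

$$\Psi(Y)\in L^2(\mathbb R^3;\mathbb C^n)\otimes\mathfrak m^{\otimes Y}$$

of finite sets $Y$ that are square integrable for $dY=\sum_j dy_1\cdots dy_j/j!$. This is the particle space tensored with a bosonic Fock space.

Put $w_y=N(\varepsilon y)^{1/2}$. The coherent state with amplitude $\sqrt\varepsilon\,w/\lambda$ purifies the initial environment, including its Poisson statistics. We may replace $\sum h_y$ by $\Lambda_Y=\sum_y[h_y,\cdot\,]$, since right multiplications do not affect the reduced state.

Let $\mathcal J$ be the space of functions $\Phi(y;Y)=\theta_y\Phi(y;Y)$, $y\in Y$, with squared norm $\int dY\sum_{y\in Y}\|\Phi(y;Y)\|^2$. Define maps from $\mathcal H$ to $\mathcal J$ by

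$$(J\Psi)(y;Y)=\theta_y\Psi(Y),\qquad (I\Psi)(y;Y)=\theta_y\Psi(Y\setminus y)\otimes w_y .$$

Then $\|I\|\lesssim1$. On $\mathcal J$, the symbol $U$ means multiplication of the component $(y;Y)$ by $U_y$.

We now shift the coherent state to the vacuum by a Weyl operator, which leaves the reduced state unchanged. The shift replaces $J$ by $J+\sqrt\varepsilon I/\lambda$ in the interaction $\lambda J^*UJ$. It leaves $\Lambda_Y$ invariant, because $[h,w_y]=0$. The initial state becomes $\psi$, placed in the sector $Y=\emptyset$, and the Hamiltonian becomes

$$H=H_f+\varepsilon\hat\Omega+\lambda J^*UJ+\sqrt\varepsilon\,(J^*UI+I^*UJ),\qquad H_f=p^2+\Lambda_Y .\tag{3}$$

Here $\hat\Omega=\mathrm{Op}^w(\Omega_0)+\lambda^{-1}I^*UI$. From now on, $Y$ lists only the excitations of the environment. The term $J^*UI$ creates one, and $I^*UJ$ removes one.

## IV. Effective equation for the resolvent

Fix

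$$K=\lceil\log_2(1/\varepsilon)\rceil,\qquad \ell=\varepsilon^{-1/6},\qquad \nu=K/\ell,\qquad \mathrm{Im}\,z=\eta=\gamma\varepsilon .$$

Here $\gamma$ is a large constant and $\varepsilon$ is small. The constants in Lemma 1 and in (C1) do not depend on $\gamma$.

Call $Y$ *admissible* if $|Y|\le K$ and no three of its points have all mutual distances $\le\ell$. Call it *separated* if $|Y|\le K$ and all distances exceed $\ell$. Let $P$ and $P_1$ be the corresponding projections, on both $\mathcal H$ and $\mathcal J$.

Put $R_0=(H_f-z)^{-1}$. For a particle operator $A$, let $\mathcal D_A$ act on the component $(y;Y)$ as $\theta_yAR_0\theta_y$, and let $\mathcal D=\mathcal D_1$. Define

$$\mathcal T=U(1+\lambda\mathcal DU)^{-1},\qquad \hat k=\hat\Omega-I^*U\mathcal D\mathcal TI,\qquad M=(H_f+\varepsilon\hat k-z)^{-1}.$$

By (A3), $\mathcal T$ is bounded. The operators $\hat k$ and $M$ preserve $Y$ and commute with $\Lambda_Y$. The next two lemmas are proved in Apps. B and C.

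**Lemma 1.** (i) For $R=R_0$ and for $R=M$,

$$\|JRJ^*P\|\lesssim1,\qquad \|JRP\|\lesssim\eta^{-1/2},\qquad \|(1+\lambda JRJ^*U)^{-1}P\|\lesssim1 .$$

For $R_0$ these bounds hold for every $\eta>0$.

(ii) If $A$ is $1$, $\mathrm{Op}(g)$ or $\mathrm{Op}(g)^*$, with $\|g\|_1\le1$, then

$$\|JAMJ^*P\|\lesssim K,\qquad \|JAMP\|\lesssim(K/\eta)^{1/2},\qquad \|(JAMJ^*-\mathcal D_A)P_1\|\lesssim\nu .$$

**Lemma 2.** Let $\Psi=(PHP-z)^{-1}\psi$ and $\psi_P(t)=e^{-itPHP}\psi$. Then

$$\|J\Psi\|\lesssim\sqrt\varepsilon\,\|\Psi\|,\qquad \|(1-P_1)I\Psi\|\lesssim\nu\|\Psi\|,\qquad \|e^{-itH}\psi-\psi_P(t)\|\lesssim\varepsilon^{1/7}e^{\eta t}.$$

These estimates show that the particle is scattered by one impurity at a time.

**Lemma 3.** Put $\Phi=\sqrt\varepsilon\,\mathcal TI\Psi$. Then

$$(H_f+\varepsilon\hat k-z)\Psi=\psi-J^*\tilde\Phi-r,\tag{4}$$

where $\tilde\Phi=P\tilde\Phi$, $r=Pr$, and

$$\|\tilde\Phi-P_1\Phi\|\lesssim\nu\sqrt\varepsilon\,\|\Psi\|,\qquad \|r\|\lesssim\nu\varepsilon\|\Psi\| .$$

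*Proof.* Define $\Delta=J\Psi+\mathcal D\Phi$. The identity $(1+\lambda U\mathcal D)\mathcal T=U$ gives

$$\lambda UJ\Psi+\sqrt\varepsilon\,UI\Psi=\Phi+\lambda U\Delta,\qquad \sqrt\varepsilon\,I^*UJ\Psi=\varepsilon(\hat k-\hat\Omega)\Psi+\sqrt\varepsilon\,I^*U\Delta .$$

Subsets of admissible sets are admissible. Hence (4) holds exactly, with $\tilde\Phi=P(\Phi+\lambda U\Delta)$ and $r=\sqrt\varepsilon\,I^*U\Delta=Pr$.

Apply $JM$ to (4) and use $JM\psi=0$. This gives

$$(1+\lambda JMJ^*U)P\Delta=(\mathcal D-JMJ^*)P\Phi-JMr,\qquad (1-P)\Delta=\mathcal D(1-P)\Phi .$$

Lemma 2 gives $\|(1-P_1)\Phi\|\lesssim\nu\sqrt\varepsilon\|\Psi\|$. Lemma 1 then yields

$$\|\Delta\|\lesssim\nu\sqrt\varepsilon\,\|\Psi\|+\gamma^{-1/2}\|\Delta\| .$$

For large $\gamma$ the last term is absorbed, and both bounds follow. ∎

## V. The quantum collision operator

On $L^2(B;\mathbb C^n\otimes\mathbb C^{n_B})$ define

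$$D(\zeta)=\theta_0(p^2+h-\zeta)^{-1}\theta_0,\qquad \tau(\zeta)=U(1+\lambda D(\zeta)U)^{-1}.$$

Thus $\lambda\tau$ is the T-matrix of one impurity. It satisfies

$$\tau(\zeta)-\tau(\zeta')=-\lambda\,\tau(\zeta)\,[D(\zeta)-D(\zeta')]\,\tau(\zeta'),\qquad \tau(\bar\zeta)=\tau(\zeta)^* .\tag{5}$$

So it extends continuously to the real axis from above, and real arguments will mean this boundary value. With $e_p(r)=e^{ip\cdot r}$, put

$$\tau_{ba}(q,p)=\Pi_b\langle e_q,\tau(p^2+\omega_a)e_p\rangle\Pi_a,\qquad k(X,p)=\Omega_0+\lambda^{-1}\sum_a\mathrm{tr}_B[N\tau_{aa}(p,p)] .$$

The bracket integrates over $r$ only and is matrix valued. The collision operator is

$$Q(F)=-i(kF-Fk^*)+\sum_{a,b}\int\frac{dq}{(2\pi)^2}\,\delta(p^2+\omega_b-q^2-\omega_a)\,\mathrm{tr}_B\big[\tau_{ba}(p,q)\,(F(X,q)\otimes N(X))\,\tau_{ba}(p,q)^*\big].\tag{6}$$

Its dual is $\mathcal Cg=i(k^*g-gk)+Gg$, where

$$Gg=\sum_{a,b}\int\frac{dq}{(2\pi)^2}\,\delta(q^2+\omega_b-p^2-\omega_a)\,\mathrm{tr}_B\big[N\,\tau_{ba}(q,p)^*g(X,q)\,\tau_{ba}(q,p)\big].$$

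We write $\mathcal L=2p\cdot\nabla_X+\mathcal C$. The operator $\mathcal C$ is bounded in the supremum norm (App. E). Hence (1) is well posed in $L^1$, and

$$\int\mathrm{tr}\,F(T)f=\int\mathrm{tr}\,F(0)\,e^{T\mathcal L}f .$$

Expanding in $G$ shows that positivity is preserved.

Taking $\zeta'=\bar\zeta$ in (5) gives the optical theorem $i(k-k^*)=G1$, so mass is conserved. Exchanging $\zeta$ and $\zeta'$ gives $\tau^*(\mathrm{Im}D)\tau=\tau(\mathrm{Im}D)\tau^*$. Now let $N\propto e^{-\beta_Bh}$ and $F=e^{-\beta_Bp^2}1$. By this identity and the energy constraint, the gain term in (6) equals $(G1)F$. Therefore $Q(F)=0$: the Maxwellian at the temperature of the impurities is an equilibrium of the collisions.

As $\lambda\to0$ we have $\tau\to U$, and (6) reduces to the golden rule with a Lamb shift.

## VI. Semiclassical limit: spinorial Boltzmann equation

Let $\|f\|_{\mathcal B}=\sup(1+|X|+|p|)|f|+[f]_{1/4}$, where $[f]_{1/4}$ is the Hölder seminorm on $\mathbb R^6$.

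**Theorem.** Assume (A1)–(A3). Let $F$ solve (1), with $Q$ given by (6) and $F(0)=F^\varepsilon(0)$. There are a universal $c>0$ and a constant $C=C(C_0,n,n_B,h)$ such that

$$\Big|\int\mathrm{tr}\big[(F^\varepsilon(T)-F(T))f\big]\,dX\,dp\Big|\le C\varepsilon^ce^{CT}\|f\|_{\mathcal B}$$

for all $0<\varepsilon\le1$, $\sqrt\varepsilon\le\lambda\le1$, $T\ge0$, all density matrices $\rho_0$, and all $n\times n$ matrix functions $f$ with $\|f\|_{\mathcal B}<\infty$.

The approximation therefore holds up to a small multiple of $\log(1/\varepsilon)$ kinetic times. For $\varepsilon$ bounded below the claim is trivial, so we keep $\varepsilon$ small.

### A. The weak form of the equation

Write $\langle g\rangle_T=\int\mathrm{tr}\,F^\varepsilon(T)g$ and $\|g\|_*=\|g\|_2+\|p\cdot\nabla_Xg\|_2$. We first prove that, for $g\in C_c^\infty(\mathbb R^6)$,

$$d_g(T):=\langle g\rangle_T-\langle g\rangle_0-\int_0^T\langle\mathcal Lg\rangle_t\,dt\qquad\text{satisfies}\qquad |d_g(T)|\lesssim\varepsilon^{1/7}e^{CT}\|g\|_* .\tag{7}$$

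Normalize $\|g\|_*=1$ and put $A=\mathrm{Op}(g)$. For $\mathrm{Re}\,s=2\gamma$ and real $E$, let

$$z=E+i\varepsilon s/2,\qquad z'=E+i\varepsilon\bar s/2 .$$

A prime denotes evaluation at $z'$. All errors below are uniform in $E$ and $\mathrm{Im}\,s$.

*Step 1: Ward identity.* Since $z-\bar z'=i\varepsilon s$,

$$\langle(H_f+\varepsilon\hat k'-z')\Psi',A\Psi\rangle-\langle\Psi',A(H_f+\varepsilon\hat k-z)\Psi\rangle=\big\langle\Psi',\big([p^2,A]+\varepsilon(\hat k'^*A-A\hat k)+i\varepsilon sA\big)\Psi\big\rangle .$$

Solve (4) for $\Psi$ and use $JAM\psi=0$. Lemmas 1–3 give

$$JA\Psi=-\mathcal D_A\Phi+O(K\nu\sqrt\varepsilon\,\|\Psi\|),$$

and the same holds for $JA^*\Psi'$. By (4), the left side of the Ward identity is therefore

$$\langle\psi,A\Psi\rangle-\langle\Psi',A\psi\rangle+\big\langle\Phi',\big(\mathcal D_A-(\mathcal D'_{A^*})^*\big)\Phi\big\rangle+O(K\nu\varepsilon\|\Psi\|\|\Psi'\|).$$

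Moreover, $[p^2,A]=-i\varepsilon\,\mathrm{Op}(2p\cdot\nabla_Xg)+O(\varepsilon^2)$. Appendix D evaluates the remaining operators. The result is

$$\langle\psi,A\Psi\rangle-\langle\Psi',A\psi\rangle=i\varepsilon\langle\Psi',\mathrm{Op}(sg-2p\cdot\nabla_Xg-b_{\zeta,\zeta'})\Psi\rangle+O(K\nu\varepsilon\|\Psi\|\|\Psi'\|).\tag{8}$$

Here $\zeta=z-\Lambda_Y$ and $\zeta'=z'-\Lambda_Y$. The symbol $b_{\zeta,\zeta'}$ equals $\mathcal Cg$ when $\zeta=\zeta'=p^2$.

*Step 2: energy shell.* Put $\phi=\min(1,|H_f-z|^{1/2})$. Appendix D also shows that

$$|\langle\Psi',\mathrm{Op}(b_{\zeta,\zeta'}-\mathcal Cg)\Psi\rangle|\lesssim\|\Psi'\|\|\phi\Psi\|+\|\phi'\Psi'\|\|\Psi\|+\sqrt\varepsilon\,\|\Psi\|\|\Psi'\| .\tag{9}$$

Distinguishing whether $|H_f-z|\le\sqrt\varepsilon$, we have

$$\phi\lesssim\varepsilon^{1/4}+\big|R_0(z+i\sqrt\varepsilon)(H_f-z)\big| .$$

Equation (4) and Lemma 1(i) at $z+i\sqrt\varepsilon$ now give

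$$\|\phi\Psi\|\lesssim\varepsilon^{1/4}\|\Psi\|+\|R_0(z+i\sqrt\varepsilon)\psi\| .$$

By the spectral theorem, $\int\|\Psi\|^2dE=\pi/\eta$ and $\int\|R_0(z+i\sqrt\varepsilon)\psi\|^2dE\le\pi\varepsilon^{-1/2}$. The integral of (9) over $E$ is thus $O(\varepsilon^{-3/4})$.

*Step 3: return to the time variable.* Put $m_a(T)=\langle\psi_P(T/\varepsilon),\mathrm{Op}(a)\psi_P(T/\varepsilon)\rangle$. Plancherel's theorem gives

$$\frac\varepsilon{2\pi}\int\langle\Psi',\mathrm{Op}(a)\Psi\rangle\,dE=\int_0^\infty e^{-sT}m_a(T)\,dT .$$

The integral of the left side of (8) over $|E|\le E_0$ tends to $2\pi i\,m_g(0)$ as $E_0\to\infty$. Consequently the Laplace transform of

$$d(T)=m_g(T)-m_g(0)-\int_0^Tm_{\mathcal Lg}(t)\,dt$$

is $O(K\nu/|s|)$ on the whole line $\mathrm{Re}\,s=2\gamma$.

Since $\|[PHP,A]\|\lesssim K$, the function $d$ has Lipschitz constant $O(\varepsilon^{-2})$. Also $d(0)=0$. Extend $d$ by zero and convolve it with a smooth bump of width $\varepsilon^3$. This changes $d$ by $O(\varepsilon)$ and cuts off the inversion integral at $|s|\sim\varepsilon^{-3}$. Hence

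$$|d(T)|\lesssim K\nu\log(1/\varepsilon)\,e^{2\gamma T}\lesssim\varepsilon^{1/7}e^{2\gamma T}.$$

Finally, $\langle a\rangle_T$ is the expectation of the anti-Wick operator of $a$. For $a=g$ and $a=\mathcal Lg$, this operator differs from $\mathrm{Op}(a)$ by $O(\varepsilon^{1/4})$ (App. D). Lemma 2 replaces $\psi_P$ by the true evolution, which proves (7).

### B. Proof of the theorem

Let $\|f\|_{\mathcal B}=1$ and $0<\alpha<1$. Appendix E constructs functions $v(t)\in C_c^\infty$, continuously differentiable in $t\in[0,T]$, with

$$\sup|v(t)-e^{(T-t)\mathcal L}f|+\sup|\partial_tv+\mathcal Lv|\lesssim\alpha^{1/4}e^{CT},\qquad \|v\|_*+\|\partial_tv\|_*\lesssim\alpha^{-j}e^{CT}.\tag{10}$$

Here $j$ is a universal integer. By Fubini's theorem,

$$\langle v(T)\rangle_T-\langle v(0)\rangle_0-\int_0^T\langle\partial_tv+\mathcal Lv\rangle_t\,dt=d_{v(T)}(T)-\int_0^Td_{\partial_tv(t)}(t)\,dt .$$

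Since $F^\varepsilon$ is positive with unit mass, (7) and (10) imply

$$|\langle f\rangle_T-\langle e^{T\mathcal L}f\rangle_0|\lesssim(\alpha^{1/4}+\varepsilon^{1/7}\alpha^{-j})\,e^{CT},$$

with a larger $C$. Choose $\alpha=\varepsilon^{1/(7j+7)}$. ∎

### C. Bloch equations and spin transfer

Let $n=n_B=2$, $h=0$, $\Omega_0=0$ and $\lambda=1$. Take the isotropic exchange interaction

$$U=u_0(|r|)+u_1(|r|)\,\vec\sigma\cdot\vec\sigma_B .$$

Write $N=N_0(X)\chi(X)$ with $\chi=(1+\vec m\cdot\vec\sigma)/2$. The polarization $\vec m(X)$ may be noncollinear, as in a domain wall.

The amplitude is $\tau_0+\tau_1\mathsf S$, where $\mathsf S$ swaps the two spins and $\tau_0,\tau_1$ are scalar. The gain term of (6) has the integrand

$$N_0\big[\,|\tau_0|^2F+|\tau_1|^2\chi\,\mathrm{tr}F+\tau_1\bar\tau_0\,\chi F+\tau_0\bar\tau_1\,F\chi\,\big].$$

Let $\bar F=(f_0+\vec s\cdot\vec\sigma)/2$ be the integral of $F$ over the directions of $p$. For rotation-invariant $a$, put $\{a\}=(2\pi)^{-2}\int\delta(q^2-p^2)\,a(q,p)\,dq$. By the optical theorem, the angular integral of $Q(F)$ is $\Gamma(\chi\,\mathrm{tr}\bar F-\bar F)-i\beta[\chi,\bar F]$, where

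$$\Gamma=N_0\{|\tau_1|^2\},\qquad \beta=N_0\big(\mathrm{Re}\,\tau_1(p,p)-\{\mathrm{Im}\,\tau_1\bar\tau_0\}\big).$$

Let $\vec\jmath$ be the angular integral of $2p\,\mathrm{tr}(\vec\sigma F)$. We obtain the Bloch equations

$$\partial_T\vec s+\nabla_X\cdot\vec\jmath=-\Gamma(\vec s-f_0\vec m)+\beta\,\vec m\times\vec s .\tag{11}$$

The source $\Gamma f_0\vec m$ polarizes the particle. It has no counterpart in the operator of [3]. Because the impurity spins are dynamical, we can also compute the spin that they absorb.

**Corollary.** In this setting, assume (A1) and (A3), that $N$ has compact support, and that $\mathrm{tr}(\rho_0p^2)\le C_0$. For $\vec\varphi\in C_c^\infty(\mathbb R^3;\mathbb R^3)$, let $\mathcal M(T)$ be the expectation of $\sum_y\vec\varphi(\varepsilon y)\cdot\vec\sigma_y$ at time $T/\varepsilon$. Then, for some $c'>0$,

$$\mathcal M(T)-\mathcal M(0)=\int_0^T\!dt\int dX\int_0^\infty\! |p|^2d|p|\;\vec\varphi\cdot\big[\Gamma(\vec s-f_0\vec m)-\beta\,\vec m\times\vec s\,\big]+O(\varepsilon^{c'}e^{CT}).$$

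The constants also depend on $\vec\varphi$ and on the support of $N$.

*Proof.* In the original model (2), let $\mathcal N=\sum_y\theta_y$ count the impurities within range of the particle. Since $U_y$ commutes with $\vec\sigma+\vec\sigma_y$, quantum expectations satisfy

$$\frac d{dT}\big(\mathcal M+\langle\vec\varphi(\varepsilon x)\cdot\vec\sigma\rangle\big)=\langle\mathrm{Op}^w(2p\cdot\nabla_X\,\vec\varphi\cdot\vec\sigma)\rangle+O(\langle\mathcal N\rangle).\tag{12}$$

The supremum of $\mathcal N$ over $x$ is a constant of motion. Its second moment is bounded, since there are $O(\varepsilon^{-3})$ unit cells, each with mean occupation $O(\varepsilon)$. Energy conservation then bounds $\langle p^2\rangle$ uniformly in time.

In the Fock representation, $\mathcal N=(J+\sqrt\varepsilon I)^*(J+\sqrt\varepsilon I)$. The Cauchy–Schwarz inequality gives

$$\langle\mathcal N\rangle\lesssim\|e^{-itH}\psi-\psi_P(t)\|+\varepsilon+\|J\psi_P(t)\|^2 .$$

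By Lemma 2 and Plancherel's theorem, $\int_0^\infty e^{-2\eta t}\|J\psi_P\|^2dt\lesssim1$. So the last term of (12) contributes $O(\varepsilon^{1/7}e^{CT})$ after integration over macroscopic time.

The other particle expectations in (12) equal the corresponding Husimi integrals up to $O(\sqrt\varepsilon)$. Both $F^\varepsilon$ and $F$ have bounded second moments in $p$; for $F$ this holds because collisions preserve $|p|$. A smooth cutoff at $|p|\sim\varepsilon^{-c/3}$ therefore costs $O(\varepsilon^{c/3})$. It leaves test functions of $\mathcal B$-norm $O(\varepsilon^{-2c/3})$, so the theorem replaces $F^\varepsilon$ by $F$. Equation (11) gives the claim. ∎

## VII. Summary

We derived the spinorial Boltzmann equation, with an error bound, from the unitary dynamics of a particle and a gas of quantum spins. One collision operator covers low density and weak coupling. It respects energy conservation, has the correct thermal equilibrium, and transfers polarization between the particle and the environment. For isotropic exchange it yields the Bloch equations and both components of the spin-transfer torque.

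The result is restricted to three dimensions, interactions of finite range and Poisson-distributed impurities. Long-range correlations of the environment and scalar external potentials of order one, which [3] allows formally, are not covered. Times beyond $\log(1/\varepsilon)$ kinetic units are not reached.

## Appendix A: Verification of (A3)

For $|Y|\le2$, let $D_Y$ be the matrix with entries $\theta_y(p^2+\sum h_y-z)^{-1}\theta_{y'}$. Let $G_Y$ be the same matrix for $H^Y$. The resolvent identity gives

$$G_Y=(1+\lambda D_YU)^{-1}D_Y,\qquad (1+\lambda D_YU)^{-1}=1-\lambda G_YU .$$

So (A3) is equivalent to a uniform bound on this inverse. In each channel the free kernel is

$$\frac{e^{i\kappa|x-x'|}}{4\pi|x-x'|},\qquad \mathrm{Im}\,\kappa\ge0 .\tag{13}$$

By Schur's test, each entry of $D_Y$ has norm at most $1/2$. Hence $\|D_Y\|\le1$, which settles the case $\lambda\sup|U|<1$.

Now let $h=0$ and $U\ge0$, and translate both balls to the origin. Then $D_Y$ is compact and norm continuous in $(\kappa,y-y')$. It tends to zero as $|\kappa|\to\infty$, by the standard high-energy bound on the free resolvent. Its off-diagonal entries tend to zero as $|y-y'|\to\infty$. By compactness and the Fredholm alternative, it suffices to exclude null vectors of $1+\lambda D_YU$ for $\mathrm{Im}\,z\ge0$ and $0\le\lambda\le1$.

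A null vector produces a nonzero decaying or outgoing solution of $(-\Delta+\lambda\sum U_y-z)\varphi=0$. For $z\notin(0,\infty)$, integration by parts and $U\ge0$ give $\varphi=0$. For $z>0$, flux conservation and Rellich's theorem show that $\varphi$ vanishes outside a ball. Unique continuation for $|\Delta\varphi|\le C|\varphi|$ then gives $\varphi=0$ [17].

## Appendix B: Proof of Lemma 1

*Free resolvent.* For fixed $Y$, the operator $JR_0J^*$ is the matrix $(\theta_yR_0\theta_{y'})_{y,y'\in Y}$. By (13), its entries are $O((1+|y-y'|)^{-1})$.

In an admissible set, join points at distance at most $\ell/2$. The resulting clusters have at most two points, and entries between different clusters contribute $O(K/\ell)$ to the norm. On a cluster, the right multiplications and the other impurities only shift $\mathrm{Re}\,z$. Appendix A therefore gives the first and third bounds in (i) for $R_0$. The second follows from $R_0R_0^*=\eta^{-1}\mathrm{Im}R_0$.

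*The self-energy.* Let $\mathcal A$ be the Banach algebra of operators $\int e^{i\varepsilon\xi\cdot x}e^{iu\cdot p}d\mu$, normed by the total variation of $\mu$. Conjugation by $e^{itp^2}$ is an isometry of $\mathcal A$, and elements of $\mathcal A$ are bounded on $L^\infty$. The free dispersive estimate gives

$$\|\theta_yAe^{-itp^2}\theta_{y'}\|\lesssim\|A\|_{\mathcal A}\min(1,|t|^{-3/2}).\tag{B1}$$

Put $N_a=N\Pi_a$. On an eigenspace of $\Lambda_Y$, with $\zeta=z-\Lambda_Y$,

$$\hat k-\hat\Omega=-\sum_a\int dy\,\mathrm{tr}_B\big[N_a(\varepsilon y)\,(UD\tau)(\zeta+\omega_a)_y\big].\tag{B2}$$

The subscript $y$ denotes translation to $y$. Since $UD\tau=UDU-\lambda UD\tau DU$, this operator has a kernel supported in $B\times B$ and bounded by $C/|r-r'|$.

Insert the Fourier representation of $N_a$. Then (B2) is an element of $\mathcal A$ with density $O(|\hat N(\xi)|\,|u|^{-1})$, supported in $|u|\le2$. In the same way, $\hat\Omega-\mathrm{Op}^w(\Omega)$ has $\mathcal A$-norm $O(\varepsilon/\lambda)=O(\sqrt\varepsilon)$. Thus $\|\hat k\|_{\mathcal A}\le C_1$ uniformly in $z$, and we take $\gamma\ge2C_1$.

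*Comparison of $M$ with $R_0$.* Regard $\hat k$ as fixed. The Dyson series gives

$$e^{-it(p^2+\varepsilon\hat k)}=W(t)e^{-itp^2},\qquad \|W(t)-1\|_{\mathcal A}\le e^{C_1\varepsilon t}-1 .$$

By (B1),

$$\|\theta_yA(M-R_0)\theta_{y'}\|\lesssim\|A\|_{\mathcal A}\int_0^\infty e^{-\eta t}(e^{C_1\varepsilon t}-1)\,t^{-3/2}dt\lesssim\sqrt\varepsilon\,\|A\|_{\mathcal A}.$$

Hence $\|JA(M-R_0)J^*P\|\lesssim K\sqrt\varepsilon\le\nu$. Also $M=R_0(1-\varepsilon\hat kM)$ and $\|\varepsilon\hat kM\|\le1$. This proves (i) for $M$.

For (ii), a translation by $u$ in (13) gives $\|\theta_yAR_0\theta_{y'}\|\lesssim(1+|y-y'|)^{-1}$. This proves the first and third bounds. For the second, (B1) yields

$$\|JAR_0P\|^2=\eta^{-1}\|JA(\mathrm{Im}R_0)A^*J^*P\|\lesssim K/\eta .\qquad∎$$

## Appendix C: Proof of Lemma 2

Let $Z$ project onto any measurable family of admissible sets, and put $R_Z=(ZHZ-z)^{-1}$ on its range. Let $\Theta$ be the indicator that the particle is within distance $\ell+1$ of $Y$. We claim that

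$$\|JR_ZJ^*Z\|\lesssim1,\qquad \|R_ZJ^*Z\|\lesssim\eta^{-1/2},\qquad \|\Theta R_ZJ^*Z\|\lesssim K\ell .\tag{C1}$$

Let $u=R_ZJ^*v$ with $v=Zv$. Then $(H_f-z)u=J^*v_1+u_1$, where

$$v_1=v-\lambda UJu-\sqrt\varepsilon\,ZUIu,\qquad u_1=-\varepsilon\hat\Omega u-\sqrt\varepsilon\,ZI^*UJu .$$

Apply $JR_0$ and invert $1+\lambda JR_0J^*U$. Lemma 1 gives

$$\|Ju\|\lesssim\|v\|+\sqrt\varepsilon\,\|u\|+\gamma^{-1/2}\|Ju\| .$$

Self-adjointness gives $\eta\|u\|^2\le\|Ju\|\|v\|$. For large $\gamma$, these two inequalities prove the first two bounds in (C1).

It follows that $\|v_1\|\lesssim\|v\|$ and $\|u_1\|\lesssim\sqrt\varepsilon\|v\|$. From (13) we have $\|\Theta R_0J^*P\|\lesssim K\ell^{1/2}$ and $\|\Theta R_0P\|\lesssim K^{1/2}\ell\,\eta^{-1/2}$. This proves the third bound.

Suppose now that the family $Z$ excludes $\emptyset$ and contains all admissible supersets of its members. Only the creation term leads into $Z$, so

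$$Z\Psi=-\sqrt\varepsilon\,R_ZJ^*U\,ZI(P-Z)\Psi .\tag{C2}$$

We use this for two kinds of families.

First let $Z_i$ be the admissible sets with $|Y|\ge i$. Then (C1) and (C2) give $\|Z_i\Psi\|\le\frac12\|Z_{i-1}\Psi\|$ for large $\gamma$. Hence $\|Z_K\Psi\|\le\varepsilon\|\Psi\|$. The case $i=1$ also gives

$$\|J\Psi\|\lesssim\sqrt\varepsilon\,\|\Psi\|,\qquad \|\Theta\Psi\|\lesssim K\ell\sqrt\varepsilon\,\|\Psi\| .$$

Next let $Z_*=P-P_1$. A first close pair can only be created near an existing point, so $\|Z_*IP_1\Psi\|\lesssim\|\Theta\Psi\|$. Therefore

$$\|Z_*\Psi\|\lesssim K\ell\sqrt\varepsilon\,\|\Psi\|,\qquad \|\Theta Z_*\Psi\|\lesssim(K\ell)^2\varepsilon\|\Psi\| .$$

Adding a point destroys admissibility only if $|Y|=K$, or if $Y$ already has a close pair and the new point is near $Y$. This and the analogous statement for separated sets give

$$\|(1-P)I\Psi\|\lesssim\|Z_K\Psi\|+\|\Theta Z_*\Psi\|\lesssim(K\ell)^2\varepsilon\|\Psi\|,$$

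$$\|(1-P_1)I\Psi\|\lesssim\|Z_K\Psi\|+\|Z_*\Psi\|+\|\Theta\Psi\|\lesssim\nu\|\Psi\| .$$

Finally, $(1-P)HP=\sqrt\varepsilon\,J^*U(1-P)IP$, and $\|J^*\|\le\sqrt{K+1}$ on the sets that occur. For $\psi\in H^2$, Duhamel's formula, the Cauchy–Schwarz inequality and Plancherel's theorem give

$$\|e^{-itH}\psi-\psi_P(t)\|\lesssim e^{\eta t}\eta^{-1/2}\Big(\int\|(1-P)H\Psi\|^2\,d\,\mathrm{Re}z\Big)^{1/2}\lesssim K^{5/2}\ell^2\sqrt\varepsilon\,e^{\eta t}\lesssim\varepsilon^{1/7}e^{\eta t}.$$

The bound extends to all $\psi$ by density. ∎

## Appendix D: Derivation of Eqs. (8) and (9)

*Averaging over positions.* For a bounded operator $V$ on $L^2(B;\mathbb C^n)$, the integral $\int V_y\,dy$ is the Fourier multiplier $\langle e_p,Ve_p\rangle$. If $V$ depends on $y$, the integral still has norm $\lesssim\sup\|V\|$. For $V(X)=\int e^{i\xi\cdot X}\hat V(\xi)\,d\xi$, write $e^{i\varepsilon\xi\cdot y}=e^{i\varepsilon\xi\cdot x}e^{-i\varepsilon\xi\cdot(x-y)}$. This gives

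$$\int V(\varepsilon y)_y\,dy=\mathrm{Op}\big(\langle e_p,V(X)e_p\rangle\big)+O\Big(\varepsilon\int|\xi|\,\|\hat V(\xi)\|\,d\xi\Big).\tag{D1}$$

Applied to (B2), it yields $\hat k=\mathrm{Op}(k_\zeta)+O(\sqrt\varepsilon)$, where

$$k_\zeta=\Omega-\sum_a\mathrm{tr}_B\big[N_a\langle e_p,(UD\tau)(\zeta+\omega_a)e_p\rangle\big],\qquad \|k_\zeta\|_2\lesssim1 .$$

Since $\lambda UD\tau=U-\tau$, we have $k_{p^2}=k$. Commuting $e^{i\varepsilon\xi\cdot x}$ and $e^{iu\cdot p}$ costs $\varepsilon|\xi||u|$. Hence

$$\hat k'^*A-A\hat k=\mathrm{Op}(k_{\zeta'}^*g-gk_\zeta)+O(\sqrt\varepsilon).$$

*The gain term.* In $\theta_yAR_0\theta_y$ and $\theta_yR_0'^*A\theta_y$ we may replace $A$ by $g(\varepsilon y,p)$, with error $O(\varepsilon\|g\|_2)$. Indeed, $e^{i\varepsilon\xi\cdot x}$ differs from $e^{i\varepsilon\xi\cdot y}$ by $O(\varepsilon|\xi|)$ on the support of $\theta_y$, and $\theta_ye^{iu\cdot p}R_0\theta_y$ is uniformly bounded. Equation (D1) then gives

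$$I^*\mathcal T'^*\big(\mathcal D_A-(\mathcal D'_{A^*})^*\big)\mathcal TI=i\,\mathrm{Op}(G_{\zeta,\zeta'}g)+O(\varepsilon).$$

Here, with $R(\zeta)=(-\Delta_r+h-\zeta)^{-1}$,

$$iG_{\zeta,\zeta'}g=\sum_a\mathrm{tr}_B\Big[N_a\big\langle\tau(\zeta'+\omega_a)e_p,\;g(X,-i\nabla_r)\big(R(\zeta+\omega_a)-R(\zeta'+\omega_a)^*\big)\tau(\zeta+\omega_a)e_p\big\rangle\Big].$$

This proves (8) with $b_{\zeta,\zeta'}=i(k^*_{\zeta'}g-gk_\zeta)+G_{\zeta,\zeta'}g$. For $\zeta=\zeta'=p^2$, the difference of resolvents is $2\pi i\,\delta(-\Delta_r+h-p^2-\omega_a)$. So $b_{p^2,p^2}=\mathcal Cg$.

*Continuity.* On the closed upper half-plane define the metric

$$\mathrm d(\zeta,\tilde\zeta)=\min\Big(1,\ \max_{a,b}\Big|\sqrt{\zeta+\omega_a-\omega_b}-\sqrt{\tilde\zeta+\omega_a-\omega_b}\Big|\Big),$$

with roots in the first quadrant. It satisfies $\mathrm d(\zeta,\tilde\zeta)\le|\zeta-\tilde\zeta|^{1/2}$ and $\mathrm d(p^2,q^2)\lesssim|p-q|^{1/2}$.

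The kernel (13) is uniformly Lipschitz in $\kappa$, also after a translation by $u$. By (5), $\tau(\zeta+\omega_a)$ is Lipschitz for $\mathrm d$, and $e_p$ is Lipschitz in $L^2(B)$. Thus $\hat b_{\zeta,\zeta'}(\xi,p)$ is bounded, Lipschitz in $p$, and Lipschitz in $\zeta,\zeta'$ for $\mathrm d$. The constants are bounded by a function $c(\xi)$ with $\int(1+|\xi|)c(\xi)\,d\xi\lesssim1$. In particular,

$$|\hat b_{\zeta,\zeta'}-\hat b_{p^2,p^2}|(\xi,p)\lesssim c(\xi)\big[\mathrm d(\zeta,p^2)+\mathrm d(\zeta',(p+\varepsilon\xi)^2)+|\varepsilon\xi|^{1/2}\big].$$

In the matrix element, $\Psi$ has momentum $p$ and $\Psi'$ has momentum $p+\varepsilon\xi$. The Cauchy–Schwarz inequality gives (9).

*Anti-Wick operators.* The anti-Wick operator of $e^{i\xi\cdot X}a(p)$ is

$$e^{-\varepsilon|\xi|^2/4}\,e^{i\varepsilon\xi\cdot x}\,(a*\mathfrak g)(p+\varepsilon\xi/2),$$

where $\mathfrak g$ is the Gaussian of variance $\varepsilon/2$. By the preceding bounds, the Fourier transforms in $X$ of $g$ and $\mathcal Lg$ are $\frac12$-Hölder in $p$. Their constants are integrable against $1+|\xi|$. So the anti-Wick operators differ from $\mathrm{Op}$ by $O(\varepsilon^{1/4})$.

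## Appendix E: Derivation of Eq. (10)

*The operator $\mathcal C$ is bounded on $\mathcal B$.* By App. D, $k$ is bounded and $\frac12$-Hölder. For $G$, fix $a,b$ and put

$$\kappa=(p^2+\omega_a-\omega_b)_+^{1/2},\qquad \varphi_p=\Pi_b\,\tau(p^2+\omega_a)e_p\,\Pi_a,\qquad (W_\kappa\varphi)(\hat q)=\kappa^{1/2}\langle e_{\kappa\hat q},\varphi\rangle .$$

The corresponding term of $Gg$ is

$$\frac1{8\pi^2}\int_{S^2}\mathrm{tr}_B\big[N\,(W_\kappa\varphi_p)^*\,g(X,\kappa\hat q)\,W_\kappa\varphi_p\big]\,d\hat q .$$

The operator $W_\kappa^*W_\kappa$ is a constant multiple of the imaginary part of (13). Hence $\|W_\kappa\|^2\lesssim\min(\kappa,1)$, which proves boundedness in the supremum norm. Differentiation gives $\|\partial_\kappa W_\kappa\|\lesssim1+\kappa^{-1/2}$.

For $|p-p'|\le1$ we have

$$|\kappa-\kappa'|\lesssim|p-p'|^{1/2},\qquad \min(\kappa,1)\,|\kappa-\kappa'|\lesssim|p-p'| .$$

The first inequality shows that $W_\kappa\varphi_p$ is $\frac14$-Hölder in $p$. The second controls the variation of $g(X,\kappa\hat q)$. The weight is preserved because $|p|\le\kappa+C$, and $N$ is Lipschitz in $X$. Thus $\mathcal C$ is bounded on $\mathcal B$.

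Free transport has norm at most $1+2t$ on $\mathcal B$. The Dyson series therefore gives $\|e^{t\mathcal L}f\|_{\mathcal B}\le e^{Ct}\|f\|_{\mathcal B}$.

*Smoothing.* Let $\mathcal R$ mollify at scale $\alpha$ in $X$ and at scale $\alpha^2$ in $p$, and then cut off smoothly at $|X|,|p|\sim1/\alpha$. Then

$$\sup|\mathcal Rg-g|\lesssim\alpha^{1/4}\|g\|_{\mathcal B},\qquad \sup\big|[\mathcal R,p\cdot\nabla_X]g\big|\lesssim\alpha\|g\|_{\mathcal B}.$$

In the commutator, the mollifier contributes $\alpha^2/\alpha$ and the cutoff contributes $\alpha\sup|p||g|$.

Put $g_t=e^{(T-t)\mathcal L}f$ and $v=\mathcal Rg_t$. Then

$$\partial_tv+\mathcal Lv=[2p\cdot\nabla_X,\mathcal R]g_t+\mathcal C(\mathcal R-1)g_t+(1-\mathcal R)\mathcal Cg_t .$$

This proves the first part of (10). For the second, move all derivatives in $v$ and in $\partial_tv=-\mathcal R\mathcal Lg_t$ onto the mollifier and the cutoff. The derivatives and the volume of the support are then bounded by fixed powers of $1/\alpha$, and so are the norms $\|\cdot\|_*$, up to the factor $e^{CT}$. ∎
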